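# Closed hyperbolic 3-manifolds with exactly $k$ totally geodesic surfaces, and Reid's conjecture on twist knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge1$ we construct infinitely many pairwise non-commensurable *closed* hyperbolic 3-manifolds containing exactly $k$ immersed totally geodesic surfaces. We also prove Reid's conjecture that every non-arithmetic hyperbolic twist knot complement contains exactly one totally geodesic surface.

## 1. Introduction

Totally geodesic surfaces are assumed connected, complete, immersed and of finite area. They are counted by their images.

### Previous results

A non-arithmetic hyperbolic 3-manifold of finite volume contains only finitely many totally geodesic surfaces. This is due to Bader–Fisher–Miller–Stover [BFMS] and, for closed manifolds, also to Margulis–Mohammadi [MM]. The first examples with a finite nonzero number were found by Fisher–Lafont–Miller–Stover [FLMS], without an exact count. In [BFMS] it is asked whether every number $k\geq1$ occurs.

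Le and Palmer [LP1, Theorem 1.2] showed that each $k$ occurs in infinitely many commensurability classes. Their examples are covers of twist knot complements, so they all have cusps.

Let $M_j$ be the complement of the twist knot with $j$ half-twists. For $j\ge2$ it contains an immersed totally geodesic thrice-punctured sphere $N$. Reid conjectured that $N$ is the only totally geodesic surface when $j\ge3$ (see [LP1, §1]). Le and Palmer proved this when the trace field has odd degree and no real subfield other than $\mathbb Q$. That covers odd primes $j$ and, by computer, odd $j\le99$. In [LP2] they proved uniqueness for the knots $7_4$ and $9_{35}$ as well.

To my knowledge, Reid's conjecture was open for every even $j$, and no closed hyperbolic 3-manifold had a known finite nonzero count.

### New results

**Theorem A.** There are infinitely many commensurability classes of closed hyperbolic 3-manifolds with the following property. For every $k\ge1$, the class contains a closed orientable manifold with exactly $k$ totally geodesic surfaces. These surfaces are embedded and pairwise disjoint.

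**Theorem B.** For every $j\ge3$, the surface $N$ is the only totally geodesic surface in $M_j$. Moreover, for every $k\ge1$, some finite cover of $M_j$ contains exactly $k$ totally geodesic surfaces.

The range of $j$ is sharp, since the figure-eight knot complement $M_2$ contains infinitely many such surfaces. The proof uses the following answer to [LP1, Questions 5.1 and 5.2].

**Theorem C.** For every $j\ge2$, the Riley polynomial of $M_j$ has Galois group $S_j$. Hence the trace field of $M_j$ has no proper subfield other than $\mathbb Q$.

Section 3 reduces the counting statements to the case $k=1$. Section 4 proves Theorems B and C. Its main new tool is an obstruction to triple points, which applies equally to closed and cusped surfaces. Section 5 proves Theorem A by Dehn filling one explicit orbifold. The choice of fillings there is not effective.

Several ideas come from earlier work:

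- The proof of Theorem C follows Osada's argument for $x^n-x-1$ [O].
- Lemma 4.2 is a case of the trace condition of [LP1].
- Lemma 5.3 is a version of the angle rigidity of [FLMS].
- Separating two cusps by a rigid surface, so that they deform independently, goes back to Neumann and Reid [NR].

## 2. Background

Let $\Gamma<\mathrm{PSL}_2(\mathbb C)$ be a lattice, possibly with torsion. For a plane $Q\subset\mathbb H^3$, let $\Gamma_Q$ be its stabilizer and $\Gamma_Q^+$ the subgroup preserving each side of $Q$. Call $Q$ *periodic* if $Q/\Gamma_Q$ has finite area. Totally geodesic surfaces correspond to $\Gamma$-orbits of periodic planes. Write $\operatorname{tg}(\Gamma)$ for the number of these orbits.

We use the following known facts.

**(F1)** The orbit of a periodic plane $Q$ is locally finite. A parabolic fixed point of $\Gamma$ lying on $\partial Q$ is fixed by a parabolic element of $\Gamma_Q^+$. If distinct periodic planes $Q,Q'$ meet, then either $Q\cap Q'$ is the axis of a hyperbolic element of $\Gamma_Q^+\cap\Gamma_{Q'}^+$, or both of its endpoints are parabolic fixed points. See [FLMS, Lemma 3.1] and [LP1, §3.1].

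**(F2)** A closed $\Gamma$-invariant set of planes is either the set of all planes or a finite union of orbits of periodic planes. Indeed, a non-periodic plane has dense orbit by Ratner [R] and Shah [S], and an infinite union of periodic orbits is dense by Mozes–Shah [MS]; see also [FLMS].

## 3. From one surface to $k$ surfaces

**Proposition 3.1.** If $\operatorname{tg}(\Gamma)=1$, then for every $k\ge1$ there is a torsion-free finite-index subgroup $\Gamma'<\Gamma$ with $\operatorname{tg}(\Gamma')=k$.

*Proof.* Let $P$ be a periodic plane. A finite-index subgroup $\Gamma'$ has the same periodic planes as $\Gamma$, so
$$\operatorname{tg}(\Gamma')=|\Gamma'\backslash\Gamma/\Gamma_P|.$$
Conjugate $\Gamma$ to have algebraic entries [MR, Chapter 3]. Then move three fixed points of hyperbolic elements of $\Gamma_P^+$ to $0,1,\infty$. Now $\Gamma<\mathrm{PSL}_2(E)$ for a Galois number field $E$, and $\Gamma_P=\{\gamma\in\Gamma:\bar\gamma=\gamma\}$.

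Let $p$ be a large prime that splits completely in $E$, and put $G=\mathrm{PSL}_2(\mathbb F_p)$. Reducing $\gamma$ and $\bar\gamma$ modulo a fixed prime above $p$ gives homomorphisms $\phi,\phi':\Gamma\to G$. For large $p$:

1. $\ker\phi$ is torsion-free, since $\Gamma$ has finitely many conjugacy classes of torsion elements.
2. $\phi\ne\phi'$, since $\Gamma\ne\Gamma_P$.
3. $\phi(\Gamma_P)=G$. Indeed, by Dickson's classification each proper subgroup of $G$ is metabelian or is $A_4$, $S_4$ or $A_5$. It therefore satisfies the law $[[x_1,x_2],[x_3,x_4]]^{60}=1$. The group $\Gamma_P$ contains a nonabelian free group, so it violates this law, and the violation survives reduction for large $p$.

By (1) and (3), $\ker\phi$ settles the case $k=1$. Replace $\Gamma$ by this torsion-free subgroup and choose $p$ again. If $k\ge3$, also require $p\equiv1\pmod{4(k-2)}$. There are infinitely many such split primes, by Chebotarev's theorem.

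The map $(\phi,\phi')$ sends $\Gamma_P$ onto the diagonal of $G\times G$. The diagonal is a maximal subgroup because $G$ is simple, so $(\phi,\phi')$ is onto by (2). Let $B<G$ be the stabilizer of a point of $\mathbb P^1(\mathbb F_p)$. For $H<G$, let $\Gamma'$ be the preimage of $H\times B$. Then $\operatorname{tg}(\Gamma')=|H\backslash G/B|$, the number of $H$-orbits on $\mathbb P^1(\mathbb F_p)$.

For $k=2$, take $H=B$. For $k\ge3$, put $d=2(k-2)$ and take
$$H=\{t\mapsto ct^{\pm1}:c\in(\mathbb F_p^\times)^d\}.$$
This lies in $G$ because $c$ and $-1$ are squares. One orbit is $\{0,\infty\}$. The others correspond to the orbits of negation on $\mathbb Z/d$, of which there are $d/2+1=k-1$. ∎

## 4. Twist knots

### 4.1. The knot group

We quote the following from [LP1, Theorem 2.1 and Corollary 2.3]. Define the Riley polynomials by
$$\Lambda_{-1}=\Lambda_0=1,\quad \Lambda_1=t+1,\quad\Lambda_2=t^2-t+1,\quad\Lambda_{j+2}=(t^2+2)\Lambda_j-\Lambda_{j-2}.$$
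Then $M_j=\mathbb H^3/\Gamma$, where $\Gamma<\mathrm{PSL}_2(\mathbb Z[z])$ for a non-real root $z$ of $\Lambda_j$. The stabilizer $\Gamma_\infty$ consists of the translations by $\mathbb Z+4z^{-1}\mathbb Z$. The group $\Gamma$ also contains $\zeta\mapsto1/(z\zeta+(-1)^jz-2)$, and therefore contains
$$g(\zeta)=\frac1{z\zeta-2}.$$
Hoste and Shanahan [HS, Theorem 1] proved that $\Lambda_j$ is irreducible of degree $j$.

### 4.2. Proof of Theorem C

Define the Fibonacci polynomials by $F_0=0$, $F_1=1$ and $F_{n+1}=tF_n+F_{n-1}$. Comparing recursions and initial values gives $\Lambda_j=F_{j+1}-(-1)^jF_j$. After substituting $-t$ for $t$ when $j$ is even, it suffices to treat the monic irreducible polynomial $f=F_{j+1}+F_j$.

Differentiating Binet's formula gives
$$(t^2+4)F_n'=n(F_{n+1}+F_{n-1})-tF_n.$$
Add the cases $n=j$ and $n=j+1$ and use the recursion. The result is
$$(t^2+4)f'=j(t+2)f+\bigl(2-(2j+1)t\bigr)F_j.$$

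Modulo any prime $p$, consecutive Fibonacci polynomials are coprime, so $f$ and $F_j$ are coprime. Hence $\gcd(f,f')$ divides $2-(2j+1)t$, which is nonzero modulo every $p$. So modulo $p$ the polynomial $f$ has at most one repeated root, and such a root has multiplicity two.

It follows that every inertia group in the splitting field is trivial or generated by a transposition. The inertia groups generate the Galois group, by Minkowski's theorem. A transitive subgroup of $S_j$ generated by transpositions is $S_j$. The statement about subfields of the trace field $\mathbb Q(z)$ follows because $S_{j-1}$ is maximal in $S_j$. ∎

Assume from now on that $j\ge3$. Then
$$\mathbb Q(z)\cap\mathbb R=\mathbb Q\qquad\text{and}\qquad \kappa:=z/\bar z+\bar z/z\notin\mathbb Q.\tag{1}$$
The first statement is immediate from Theorem C. For the second, suppose $\kappa\in\mathbb Q$, and let $z,z_2,\dots,z_j$ be the roots of $\Lambda_j$. By 2-transitivity, the $j-1$ distinct numbers $z_i/z$ are roots of $X^2-\kappa X+1$. Thus $j=3$ and $z_2z_3=z^2$. Then $z^3\in\mathbb Q$, whereas the minimal polynomial of $z$ is $t^3+t^2+2t+1$.

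### 4.3. Walls, edges and diagonals

Let $P$ be the vertical plane over $\mathbb R$. Conjugating the translation by $4/z$ by $g$ gives $\zeta\mapsto\zeta/(4\zeta+1)$. Together with $\zeta\mapsto\zeta+1$, this generates the congruence group $\Gamma_0(4)$. So $P$ is periodic, and its image is $N$ [LP1, §2.2]. Call the $\Gamma$-translates of $P$ *walls*.

The ideal quadrilateral with vertices $\infty,-1,-\frac12,0$ is a fundamental domain for $\Gamma_0(4)$. Its translates tile $P$, and we transport this tiling to every wall. Call the sides of the tiles *edges*.

Every edge in $P$ is $\Gamma_0(4)$-equivalent to $e=(\infty,0)$ or to $g(e)=(0,-\frac12)$. So all edges are $\Gamma$-equivalent to $e$. The edge $e$ lies in a second wall, namely the vertical plane $P'=g^{-1}P$ over $z^{-1}\mathbb R$.

For a periodic plane $Q$, let $\mathcal A_Q$ be the $\mathbb Q$-span of the preimage of $\Gamma_Q^+$ in $\mathrm{SL}_2(\mathbb Q(z))$. It is a $\mathbb Q$-algebra. Elements of $\Gamma_Q^+$ have real trace, so by (1) *every element of $\mathcal A_Q$ has rational trace*.

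**Lemma 4.1 (no triple points).** No periodic plane meets an edge in exactly one point.

*Proof.* We first show that if two periodic planes $Q_1,Q_2$ meet in a geodesic $L$, then $\mathcal A_{Q_1}\cap\mathcal A_{Q_2}$ contains an invertible trace-zero matrix whose fixed points are the endpoints of $L$.

If $L$ is the axis of a common hyperbolic element $\gamma$, take $\gamma-\gamma^{-1}$. Otherwise, use coordinates in which $L=(0,\infty)$. By (F1), each $\mathcal A_{Q_i}$ contains nonzero multiples $sE_{12}$ and $s'E_{21}$ of the elementary matrices. The number $ss'$ is the trace of their product, so it is rational. Their commutator is $ss'\operatorname{diag}(1,-1)$. Hence both algebras contain $\operatorname{diag}(1,-1)$.

Now suppose that a periodic plane $Q$ meets $e$ only at the point of height $h$. By the above, $v=\operatorname{diag}(1,-1)$ lies in $\mathcal A_P\cap\mathcal A_{P'}$. The geodesics $Q\cap P$ and $Q\cap P'$ give matrices
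$$v_0\in\mathcal A_Q\cap\mathcal A_P,\qquad v_1\in\mathcal A_Q\cap\mathcal A_{P'},\qquad v_i=\begin{pmatrix}a_i&b_i\\c_i&-a_i\end{pmatrix}.$$
Any two of $v,v_0,v_1$ lie in a common algebra. So $\operatorname{tr}(vv_i)$, $\operatorname{tr}(v_i^2)$ and $\operatorname{tr}(v_0v_1)$ are rational. In turn, $a_i$, $b_ic_i$ and $b_0c_1+b_1c_0$ are rational.

Both geodesics are semicircles crossing $e$ at height $h$. Their endpoints lie on $\mathbb R$ and on $z^{-1}\mathbb R$ respectively. The product of the fixed points of $v_i$ is $-b_i/c_i$, so
$$b_0/c_0=h^2,\qquad b_1/c_1=h^2\,\bar z/z.$$
Therefore
$$2+\kappa=\frac{(b_0c_1+b_1c_0)^2}{(b_0c_0)(b_1c_1)}\in\mathbb Q,$$
contradicting (1). ∎

**Lemma 4.2.** The only periodic planes containing $e$ are $P$ and $P'$. The only periodic plane containing a diagonal of a tile of $P$ is $P$.

*Proof.* For $x\in\mathbb Q\cup\{\infty\}$, choose a nonzero rational nilpotent matrix $n_x$ whose kernel is the line $x$. The parabolic elements of $\Gamma$ fixing $x$ have the form $I+sn_x$. Let $U_x$ be the $\mathbb Q$-span of the numbers $s$ that occur. Conjugating $\Gamma_\infty$ by $g$ and by $g^2$, and translating by $-1$, gives
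$$U_\infty=U_{-1/2}=\mathbb Q+\mathbb Qz^{-1},\qquad U_0=U_{-1}=\mathbb Q+\mathbb Qz.$$

Let $Q\neq P$ be a periodic plane containing a geodesic $(x,x')$ with $x,x'\in\mathbb Q\cup\{\infty\}$. By (F1), $\Gamma_Q^+$ contains parabolics $I+sn_x$ and $I+s'n_{x'}$. Their product has rational trace, and $\operatorname{tr}(n_xn_{x'})\in\mathbb Q^\times$, so $ss'\in\mathbb Q^\times$.

The circle $\partial Q$ is the unique circle through $x'$ that is invariant under $I+sn_x$. Since $Q\ne P$, the number $s$ is not rational, and so neither is $s'$.

The diagonals are equivalent to $(\infty,-\frac12)$ or $(0,-1)$. In these cases $ss'\in\mathbb Q$ would be a quadratic equation for $z^{-1}$ or $z$. This is impossible because $j\ge3$.

For $e$, write $s=p+q/z$ and $s'=p'+q'z$ with $qq'\ne0$. Since $z^{-1},1,z$ are linearly independent over $\mathbb Q$, we get $p=0$. Hence $Q=P'$. ∎

**Corollary 4.3.** If a periodic plane $Q$ meets a wall different from $Q$, then $Q$ is a wall and the intersection is an edge.

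*Proof.* By Lemma 4.1 the intersection is a complete geodesic that crosses no edge of the tiling. So it is an edge or a diagonal. Now apply Lemma 4.2. ∎

**Lemma 4.4.** Every periodic plane meets a wall.

*Proof.* Let $C$ be the closure of a component of the complement of the walls, and let $\Gamma_C$ be its stabilizer. A periodic plane in the interior of $C$ would have its stabilizer inside $\Gamma_C$. So it suffices to prove that $\Gamma_C$ is elementary.

Every edge lies in two walls, and by Corollary 4.3 walls meet only along edges. Hence $C$ is a convex polyhedron whose faces are tiles.

The three cusps of $\Gamma_0(4)$ are represented by $\infty$, $g(\infty)$ and $g^2(\infty)$. So the vertical walls are the $\Gamma_\infty$-translates of $P$, $g^{-1}P$ and $g^{-2}P$. These three planes lie over
$$\mathbb R,\qquad z^{-1}\mathbb R,\qquad 2z^{-1}+\mathbb R.$$
Thus the vertical walls cut $\mathbb C$ into parallelograms. Since $N$ has finite area, a high enough horoball at $\infty$ meets no other wall. It follows that exactly four faces of $C$ meet at each ideal vertex, and that each vertex has trivial stabilizer in $\Gamma_C$.

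The quotient $C/\Gamma_C$ is compact apart from finitely many ends at these vertices, because $M_j$ is compact outside its cusp and the walls are locally finite. Cut off the vertices equivariantly by planes. This gives a convex set $C_0$ on which $\Gamma_C$ acts freely and cocompactly. In particular, $\Gamma_C$ is convex cocompact.

Collapse each new face to a point. This gives the nonempty closed surface $\partial C_0/\Gamma_C$ a cell structure with quadrilateral faces and 4-valent vertices, so its Euler characteristic is $0$. This surface is also homeomorphic to the conformal boundary of $\mathbb H^3/\Gamma_C$. If $\Gamma_C$ were non-elementary, that boundary would be hyperbolic and would have negative Euler characteristic. ∎

*Proof of Theorem B.* By Lemma 4.4 and Corollary 4.3, every periodic plane is a wall. So $\operatorname{tg}(\Gamma)=1$, and Proposition 3.1 gives the covers. ∎

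## 5. Closed manifolds

The notation of this section is independent of Section 4. Put
$$F=\mathbb Q(\sqrt5),\qquad \nu=2/\sqrt5,\qquad \mu=2-\nu=\sec^2(\pi/10).$$

### 5.1. A two-cusped orbifold

In the upper half-space, let $a_0,a_1,b_0,b_1$ be the reflections in the vertical planes $\operatorname{Re}\zeta=0,1$ and $\operatorname{Im}\zeta=0,1$. Let $c$ be the reflection in the hemisphere over $|\zeta|^2=\mu$. Let $r$ be the reflection in the hemisphere $P$ over $|\zeta-1-i|^2=\nu$.

Let $\Pi$ be the region over the unit square and above both hemispheres. On the square we have $|\zeta|^2+|\zeta-1-i|^2\le2=\mu+\nu$, with equality only at the corners. Since $\mu>1$, the two open discs under the hemispheres cover the closed square. So $\Pi$ has finite volume, and its only ideal vertex is $\infty$.

The face $c$ meets $a_1$ and $b_1$ at angle $\pi/10$, and all other dihedral angles are right angles. The face $\Pi\cap P$ meets exactly $a_1$, $b_1$ and $c$. It is a compact triangle with angles $\pi/2,\pi/10,\pi/10$.

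Thus $\Pi$ is a Coxeter polyhedron. Let $\hat\Gamma$ be its reflection group, and let $W=\langle a_0,a_1,b_0,b_1,c\rangle$. The $\hat\Gamma$-translates of $P$ are pairwise disjoint. Call them *walls*, and call the closures of the complementary regions *chambers*. One chamber is $W\Pi$.

Let $G$ and $\Delta$ be the orientation-preserving subgroups of $W$ and of $\langle a_1,b_1,c\rangle$. The orbifold $Y=W\Pi/G$ has totally geodesic boundary $T=P/\Delta=S^2(2,10,10)$. It has one cusp, with cross-section $S^2(2,2,2,2)$. The translations of this cusp are generated by
$$\alpha=a_1a_0:\zeta\mapsto\zeta+2,\qquad\beta=b_1b_0:\zeta\mapsto\zeta+2i.$$

Let $X=\mathbb H^3/\Gamma$ be the double of $Y$ along $T$. Here $\Gamma=\langle G,G'\rangle$ with $G'=rGr$. It is normal in $\hat\Gamma$, with coset representatives $1,r,a_1,ra_1$. The second cusp of $X$ has translations $\alpha'=r\alpha r$ and $\beta'=r\beta r$.

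**Lemma 5.1.** If a $\Gamma$-periodic plane $Q$ meets no wall, then $\Gamma_Q^+$ contains a $\Gamma$-conjugate of $\alpha$, $\beta$, $\alpha'$ or $\beta'$.

*Proof.* The statement is invariant under $\hat\Gamma$, so assume $Q\subset W\Pi$. Put $\lambda=\sqrt\nu$, and call the points of $1+i+2\mathbb Z[i]$ *centres*. The hemispheres of radius $\lambda$ about the centres are walls bounding $W\Pi$. So each $W$-translate of $\partial Q$ misses the open discs of radius $\lambda$ about the centres, and is not the boundary of one of them.

Suppose $Q/\Gamma_Q$ is noncompact. Then some $W$-translate of $\partial Q$ is a line. If this line is neither horizontal nor vertical, the projection of the centres to its normal is dense or has spacing at most $\sqrt2<2\lambda$. The line would then meet one of the discs. So it is horizontal or vertical, and is preserved by $\alpha$ or $\beta$, as required.

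We now show that $Q/\Gamma_Q$ cannot be compact. If it is, the $W$-translates of $\partial Q$ are circles of bounded radius, and by local finiteness one of them has maximal radius $R$. Using the vertical reflections and the diagonal symmetry of $\Pi$, we may assume it is the circle $|\zeta-\zeta_0|=R$, where $\zeta_0=s+it$ and $0\le t\le s\le1$. Its image under $c$ has radius $\mu R/\bigl||\zeta_0|^2-R^2\bigr|$. Maximality gives
$$\bigl||\zeta_0|^2-R^2\bigr|\ge\mu.$$

*Case 1: $R^2\le|\zeta_0|^2-\mu$.* Let $d=|\zeta_0-1-i|$. Then $d^2\le2-|\zeta_0|^2\le\nu-R^2$, so $(R-d)^2\le\nu-2Rd$. Hence the circle meets the open disc about $1+i$ or equals its boundary. Both are excluded.

*Case 2: $R^2\ge|\zeta_0|^2+\mu$.* Each centre is either *inner*, at distance at most $R-\lambda$ from $\zeta_0$, or *outer*, at distance at least $R+\lambda$. The centre $1-i$ is inner, because
$$|1-i-\zeta_0|^2\le2+|\zeta_0|^2\le R^2+\nu<(R+\lambda)^2.$$
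Follow the infinite staircase
$$1-i,\quad-1-i,\quad-1-3i,\quad-3-3i,\quad-3-5i,\quad\dots$$
For one step, let $p$ and $q$ be the absolute values of the components, along and across the step, of the vector from $\zeta_0$ to the step's midpoint. The pairs $(p,q)$ that occur are
$$(s,\,1+t),\qquad(2n+t,\,2n-1+s),\qquad(2n+s,\,2n+1+t)\qquad(n\ge1).$$
All of them satisfy $p\le2q$.

The distances $d_1,d_2$ from $\zeta_0$ to the two ends of the step satisfy $|d_1^2-d_2^2|=4p$ and $d_1+d_2\ge2\sqrt{p^2+q^2}$. Therefore
$$|d_1-d_2|\le4/\sqrt5=2\nu<2\lambda.$$
So no step leads from an inner centre to an outer one. The whole unbounded staircase is then inner, which is absurd. ∎

### 5.2. Deformations of $G$

Put $A=a_1c$, $B=b_1c$, $x=a_0c$ and $y=b_0c$. The Coxeter presentation of $W$ gives
$$G=\langle A,B,x,y\mid A^{10},\,B^{10},\,(AB^{-1})^2,\,x^2,\,y^2,\,(xy)^2,\,(Ay)^2,\,(Bx)^2\rangle.$$
Here $\Delta=\langle A,B\rangle$ and $\alpha\beta=(AB^{-1})(xy)$.

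Let $V=F^3$, with the quadratic form $x_1^2+x_2^2-\nu x_3^2$. Identify $\mathrm{PSL}_2(\mathbb C)$ with $\mathrm{SO}(V_{\mathbb C})$ so that $P$ is the projective model of the hyperbolic plane given by $V_{\mathbb R}$. The stabilizer of $P$ is then $\mathrm{SO}(V_{\mathbb R})$, and conjugation by $r$ is complex conjugation of matrices.

The points
$$\mathbf A=(\nu,0,1),\qquad\mathbf B=(0,\nu,1),\qquad\mathbf Z=(0,0,1)$$
span an isosceles right triangle. Its hypotenuse has hyperbolic cosine $1/(1-\nu)=\cot^2(\pi/10)$, so its acute angles are $\pi/10$. We may therefore take it to be $\Pi\cap P$, with $A$, $B$ and $AB^{-1}$ fixing $\mathbf A$, $\mathbf B$ and $\mathbf Z$. Its sides are defined over $F$, so $\Delta$ has entries in $F$.

Every involution of $\mathrm{SO}(V_{\mathbb C})$ is the half-turn $h_{\mathbf v}$ about a non-isotropic vector $\mathbf v$. It inverts $A$ exactly when $\mathbf v\perp\mathbf A$, and similarly for $B$. Two distinct half-turns commute exactly when their vectors are orthogonal.

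Fix an $F$-basis $\mathbf e_1,\mathbf e_2$ of $\mathbf A^\perp$. For $u\in\mathbb C$, put $\mathbf y=\mathbf e_1+u\mathbf e_2$, and let $\mathbf x$ span $\{\mathbf y,\mathbf B\}^\perp$. This is a line because $\mathbf B\notin\mathbf A^\perp$. For all but finitely many $u$, both $\mathbf x$ and $\mathbf y$ are non-isotropic. For such $u$ the presentation gives a representation
$$\tau_u:G\to\mathrm{SO}(V_{\mathbb C}),\qquad\tau_u|_\Delta=\mathrm{id},\quad\tau_u(x)=h_{\mathbf x},\quad\tau_u(y)=h_{\mathbf y}.$$
This family has two properties.

**(R1)** The entries of $\tau_u(g)$ are rational functions of $u$ over $F$. In particular, $\tau_u(G)$ preserves $P$ when $u$ is real.

**(R2)** The inclusion of $G$ is $\tau_{u_0}$ for some $u_0\in\mathbb C$. Every nearby representation that is the identity on $\Delta$ equals $\tau_u$ for some $u$ near $u_0$.

For (R2), the relations force the stated orthogonality conditions. The omitted direction $\mathbf y=\mathbf e_2$ does not give the inclusion, because it is real and $G$ does not preserve $P$.

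**Lemma 5.2.** Let $m>5$ be prime. Suppose that $u$ is near $u_0$ and that $\tau_u(\alpha\beta)$ is a rotation through $2\pi/m$. Then $u$ lies in a number field $E'\supset F$, stable under complex conjugation, with the following property: $E\cap E'\subset\mathbb R$ for every number field $E\subset\mathbb C$ in which $m$ is unramified.

*Proof.* Write $\tau_u(xy)=h_{\mathbf O}$, so that $\tau_u(\alpha\beta)=h_{\mathbf Z}h_{\mathbf O}$. The hypothesis says that
$$\frac{\langle\mathbf Z,\mathbf O\rangle^2}{\langle\mathbf Z,\mathbf Z\rangle\langle\mathbf O,\mathbf O\rangle}=\cos^2(\pi/m).\tag{2}$$
In particular, we can scale so that $\mathbf O=(\xi+1,\eta+1,1)$.

Expand $\langle\mathbf A,\mathbf B\rangle$ in the orthogonal basis $\mathbf x,\mathbf y,\mathbf O$. Since $\mathbf A\perp\mathbf y$ and $\mathbf B\perp\mathbf x$, we get $\langle\mathbf A,\mathbf B\rangle\langle\mathbf O,\mathbf O\rangle=\langle\mathbf A,\mathbf O\rangle\langle\mathbf B,\mathbf O\rangle$. That is,
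$$(\xi+1)^2+(\eta+1)^2-\nu=-\nu\xi\eta.\tag{3}$$
Put $\varepsilon=\tan^2(\pi/m)$ and $S=\xi+\eta$. Equations (2) and (3) become
$$\xi\eta=1+\varepsilon,\qquad S^2+2S=\mu\varepsilon.$$
Thus $L=F(\varepsilon,S)$ is a real field. Define
$$E'=L(\xi,\eta)=L(\sqrt D),\qquad D=(\xi-\eta)^2=S^2-4-4\varepsilon.$$
This field is stable under complex conjugation. The vectors $\mathbf A$ and $\mathbf O$ are independent at $u_0$, since $A$ and $xy$ have different axes, and so they are independent near $u_0$. As $\mathbf y$ is orthogonal to both, $u\in E'$.

We show that $E'/L$ is ramified at a prime above $m$. With $\omega=e^{2\pi i/m}$ we have $\varepsilon=-(1-\omega)^2/(1+\omega)^2$. The field $F_m=F(\varepsilon)=F(\cos(2\pi/m))$ is unramified over $F$ away from $m$. In $F_m$, the element $\varepsilon$ is a uniformizer at the primes above $m$ and a unit at all other primes.

At a prime of $F_m$ above $5$, the element $\mu$ has valuation $-1$. So does $(S+1)^2=1+\mu\varepsilon$, which is therefore not a square in $F_m$. Hence $t^2+2t-\mu\varepsilon$ is the minimal polynomial of $S$ over $F_m$.

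By Hensel's lemma, this polynomial has a root congruent to $-2$ in the completion of $F_m$ at a prime above $m$. So $L$ has a prime $\mathfrak m$ above $m$ at which $\varepsilon$ is a uniformizer and $S\equiv-2$. Using $S+2=\mu\varepsilon/S$, we find
$$D/\varepsilon=\mu(S-2)/S-4\equiv2\mu-4=-2\nu\not\equiv0\pmod{\mathfrak m}.$$
Thus $D$ is a uniformizer at $\mathfrak m$, and $E'/L$ is ramified there.

If $E\cap E'$ contained a non-real element, that element would generate $E'$ over $L$, and so $E'\subset LE$. But $LE/L$ is unramified above $m$. ∎

### 5.3. The Dehn fillings

Let $X^0$ be $X$ with two small cusp neighbourhoods removed. For nonzero Gaussian integers $\sigma=p+qi$ and $\sigma'=p'+q'i$, let $X(\sigma,\sigma')$ be the closed orbifold obtained by attaching two solid pillows to $X^0$, killing $\alpha^p\beta^q$ and $\alpha'^{p'}\beta'^{q'}$. The cores have cone orders $\gcd(p,q)$ and $\gcd(p',q')$.

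We use Thurston's hyperbolic Dehn filling theorem for orbifolds [DM], [BP, Appendix B], in the following form. Suppose $|\sigma_n|,|\sigma_n'|\to\infty$. Then for large $n$:

**(D1)** The orbifold $X_n=X(\sigma_n,\sigma_n')$ is hyperbolic, say $X_n=\mathbb H^3/\Gamma_n$. The surjective holonomy maps $\rho_n:\Gamma\to\Gamma_n$ converge to the inclusion of $\Gamma$. The developing maps of $X^0\subset X_n$ converge smoothly on compact sets to that of $X^0\subset X$.

**(D2)** The complex lengths $\ell(\rho_n\alpha)$ and $\ell(\rho_n\beta)$, taken near $0$, satisfy $p_n\ell(\rho_n\alpha)+q_n\ell(\rho_n\beta)=\pm2\pi i$, and their ratio tends to the cusp shape. The same holds at the second cusp.

Both cusps are square, so (D2) gives
$$\ell(\rho_n\alpha)^2\sim-4\pi^2/\sigma_n^2,\qquad\ell(\rho_n\beta)^2\sim4\pi^2/\sigma_n^2.\tag{4}$$
The same formulas hold for $\alpha',\beta'$, with $\overline{\sigma_n'}$ in place of $\sigma_n$.

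Triangle groups are locally rigid, so we may normalize $\rho_n|_\Delta=\mathrm{id}$. By (R2), there are $u_n,u_n'\to u_0$ such that
$$\rho_n(g)=\tau_{u_n}(g),\qquad\rho_n(rgr)=\overline{\tau_{u_n'}(g)}\qquad(g\in G).$$

By (D1), the developed image of $P$ is a small $\Delta$-invariant graph over $P$. So after a small isotopy, $T$ is embedded and totally geodesic in $X_n$, with lift $P$. The planes in $\Gamma_nP$ are therefore pairwise disjoint. The two complementary regions adjacent to $P$ have stabilizers $\rho_n(G)$ and $\rho_n(G')$.

**Choice of the first slope.** Say that two planes cross *obliquely* if they meet in a geodesic at an angle other than $\pi/2$. Let $\mathcal B$ be the set of planes that cross no wall of $\Gamma$ obliquely. This set is closed and $\Gamma$-invariant, and it is not the set of all planes. By (F1) and (F2), it is a countable discrete set of $\Gamma$-periodic planes.

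For each $Q\in\mathcal B$, fix a basis of $V_{\mathbb C}$ in which the stabilizer of $Q$ in $\mathrm{SO}(V_{\mathbb C})$ consists of real matrices. Consider the entries of $\tau_u(g)$ in these bases, for all $g\in G$. Let $\mathcal F$ be the countable set of non-constant rational functions of $u$ that arise in this way.

The rational function
$$\varphi(u)=\operatorname{tr}_V\tau_u(\alpha)-3=2\cosh\ell(\tau_u\alpha)-2$$
vanishes at $u_0$. By (4), it is non-constant and $\varphi(u_n)\sim-4\pi^2/\sigma_n^2$. For each $f\in\mathcal F$, comparing orders of vanishing gives integers $d,e\ge1$ and a constant $C\ne0$ with
$$(f(u)-f(u_0))^e\sim C\varphi(u)^d\qquad(u\to u_0).$$

Choose $\theta\notin\frac\pi2\mathbb Z$ such that $C\exp(-2di\theta)\notin\mathbb R$ for every $f\in\mathcal F$. Only countably many values of $\theta$ are excluded. Choose Gaussian integers $\sigma_n=p_n+q_ni\to\infty$ with $\arg\sigma_n\to\theta$. Then, for any choice of $\sigma_n'\to\infty$,
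$$\text{for each }f\in\mathcal F,\qquad f(u_n)-f(u_0)\notin\mathbb R\quad\text{for all large }n.\tag{5}$$

**Choice of the second slope.** The equation $\tau_u(\alpha^{p_n}\beta^{q_n})=1$ is defined over $F$ and fails at $u_0$. So it has finitely many solutions. They generate a number field $E_n\supset F$ that is stable under complex conjugation and depends only on $\sigma_n$.

Choose primes $m_n\to\infty$ with $m_n$ unramified in $E_n$, and put $\sigma_n'=m_n(1+i)$. Then $u_n\in E_n$, and $\tau_{u_n'}(\alpha\beta)$ is a rotation through $2\pi/m_n$. Let $E_n'$ be the field given by Lemma 5.2. By (R1),
$$\rho_n(G)\text{ has entries in }E_n,\qquad\rho_n(G')\text{ has entries in }E_n',\qquad E_n\cap E_n'\subset\mathbb R.\tag{6}$$

### 5.4. Uniqueness of the surface

We use the following consequence of Gauss–Bonnet twice. If a finite-area hyperbolic surface is cut along disjoint simple closed geodesics, each piece has non-elementary fundamental group. It applies to 2-orbifolds by passing to a finite cover.

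**Lemma 5.3.** For large $n$, no $\Gamma_n$-periodic plane crosses a plane of $\Gamma_nP$ obliquely.

*Proof.* It suffices to consider a periodic plane $Q\ne P$ that meets $P$. The planes of $\Gamma_nP$ cut $Q$ along disjoint geodesics, which are axes by (F1). Consider the two pieces of $Q$ adjacent to $Q\cap P$. Their stabilizers in $(\Gamma_n)_Q^+$ are non-elementary groups $H<\rho_n(G)$ and $H'<\rho_n(G')$.

Let $r_Q$ be the reflection in $Q$, and put $w=r_Qr\in\mathrm{SO}(V_{\mathbb C})$. Since $r_Q$ commutes with $H$,
$$w\bar hw^{-1}=h\qquad\text{for all }h\in H.$$
The centralizer of $H$ is trivial, so $w$ is the only solution of these equations in $\mathrm{SO}(V_{\mathbb C})$. The equations have coefficients in $E_n$. Hence $w$ is fixed by $\operatorname{Aut}(\mathbb C/E_n)$ and has entries in $E_n$.

The same argument with $H'$ shows that $w$ has entries in $E_n'$. By (6), $w$ is real. So $r$ commutes with $r_Q$, which means that $Q\perp P$. ∎

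**Proposition 5.4.** $\operatorname{tg}(\Gamma_n)=1$ for all large $n$.

*Proof.* Suppose not. Along a subsequence there are $\Gamma_n$-periodic planes $Q_n\notin\Gamma_nP$.

*Step 1: a limit plane.* Each component of the preimage of a filling pillow is cocompact under an elementary subgroup of $\Gamma_n$. It therefore lies within finite distance of a geodesic and contains no plane. So the image of $Q_n$ meets $X^0$. By (D1), after translating by $\Gamma_n$ and passing to a subsequence, the planes $Q_n$ converge to a plane $Q$.

Oblique crossing is an open condition, and $\rho_n(\gamma)P\to\gamma P$ for each $\gamma\in\Gamma$. By Lemma 5.3, *every subsequential limit of $\Gamma_n$-periodic planes lies in $\mathcal B$*. In particular $Q\in\mathcal B$, and $H=\Gamma_Q^+$ is a finitely generated Fuchsian group of finite co-area.

*Step 2: $\rho_n(H)$ preserves $Q_n$.* Choose a compact neighbourhood $U$ of $Q$ in the space of planes with $U\cap\mathcal B=\{Q\}$. Let $U_n$ be the set of $\Gamma_n$-periodic planes in $U$. By Step 1, any given neighbourhood of $Q$ contains $U_n$ for large $n$.

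Let $h$ range over a finite symmetric generating set of $H$. Since $hQ=Q$ and $\rho_n(h)\to h$, for large $n$ we have $\rho_n(h)U_n\subset U$, and hence $\rho_n(h)U_n\subset U_n$. So $\rho_n(H)$ preserves $U_n$.

Pick hyperbolic elements $h_1,h_2\in H$ with four distinct fixed points. For large $n$, their images under $\rho_n$ are loxodromic with four distinct fixed points. If a circle misses a fixed point of a loxodromic element, then its forward or backward iterates shrink to a point, and the corresponding planes leave $U$. So the boundary of every plane in $U_n$ contains all four fixed points. It follows that
$$U_n=\{Q_n\}\qquad\text{and}\qquad\rho_n(H)Q_n=Q_n.$$

*Step 3: each possibility for $Q$ gives a contradiction.*

(a) *$Q$ is a wall $\gamma P$, with $\gamma\in\Gamma$.* Then $\rho_n(\gamma)P\in U_n$ for large $n$. So $Q_n=\rho_n(\gamma)P$, contrary to the choice of $Q_n$.

(b) *$Q$ meets no wall.* By Lemma 5.1 and Step 2, there is $\gamma\in\{\alpha,\beta,\alpha',\beta'\}$ such that $\rho_n(\gamma)$ preserves a plane for all large $n$. Its complex length is near $0$, so it is real or purely imaginary. Thus $\ell(\rho_n\gamma)^2$ is real. This contradicts (4), because $\theta\notin\frac\pi2\mathbb Z$ and $\arg\sigma_n'=\pi/4$.

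(c) *$Q$ crosses a wall orthogonally.* Replacing $Q$ and $Q_n$ by $\gamma Q$ and $\rho_n(\gamma)Q_n$ for a suitable $\gamma\in\Gamma$, we may assume that the wall is $P$. Since $T$ is compact, (F1) shows that the walls cut $Q$ along axes of hyperbolic elements. In particular, $Q\cap P$ is the axis of some hyperbolic $\delta\in H\cap\Delta$.

The plane $Q_n$ is invariant under $\rho_n(\delta)=\delta$, so it contains this axis. It is orthogonal to $P$ by Lemma 5.3. Therefore $Q_n=Q$.

The stabilizer $H\cap G$ of the piece $Q\cap W\Pi$ is non-elementary. So it contains an element $g$ that does not preserve $Q\cap P$, and then $gP\ne P$.

Both $\tau_{u_0}(g)=g$ and $\tau_{u_n}(g)=\rho_n(g)$ preserve $Q$. In the basis fixed for $Q$, each entry of $\tau_u(g)$ is therefore real at $u_0$ and at $u_n$ for infinitely many $n$. By (5), each entry is constant, so $\tau_u(g)=g$ for all $u$. Taking $u$ real and applying (R1) gives $gP=P$, a contradiction. ∎

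*Proof of Theorem A.* For large $n$, the group $\Gamma_n$ is a cocompact lattice with $\operatorname{tg}(\Gamma_n)=1$. By Proposition 3.1, for every $k\ge1$ the orbifold $X_n$ has a closed orientable manifold cover with exactly $k$ totally geodesic surfaces. These surfaces are the components of the preimage of the embedded suborbifold $T$, so they are embedded and pairwise disjoint.

The group $\Gamma_n$ contains a rotation of odd order $m_n$, so its invariant trace field contains $\cos(2\pi/m_n)$. The degrees of these number fields are therefore unbounded. The invariant trace field is a commensurability invariant [MR, Chapter 3], so the groups $\Gamma_n$ lie in infinitely many commensurability classes. ∎
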